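# Extreme local maxima of the Gaussian free field on planar percolation clusters: universality and a phase transition

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\omega$ be Bernoulli bond percolation on $\mathbb Z^2$ with parameter $p\in(1/2,1]$. Put $q=1-p$, and let $\mathcal C$ be the infinite cluster. We write $\mathbf P,\mathbf E$ for the law of $\omega$, and $P,E$ for probabilities given $\omega$. Let $\Lambda(x,r)$ be the Euclidean lattice ball and $V_N=(0,N)^2\cap\mathbb Z^2$. The effective conductivity is
$$a=\inf_f\mathbf E\Big[1_{\{0\in\mathcal C\}}\sum_{i=1,2}1_{\{\{0,e_i\}\text{ open}\}}(\delta_{i1}+f\circ\tau_{e_i}-f)^2\Big]>0,\tag{1.1}$$
where $f$ ranges over bounded local functions and $\tau$ is the shift.

For finite $U$, let $G_U$ be $2\pi a$ times the Green function of the Laplacian of the open graph, with zero boundary values outside $U$. We set it to zero at vertices not connected to $U^c$. Let $\varphi^U$ be the centred Gaussian field with covariance $G_U$, and let $\varphi$ be $\varphi^{V_N}$ restricted to $\mathcal C\cap V_N$. Given a centring $b_N$, define
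$$\eta_N=\sum_{x\in\mathcal C\cap V_N}1\Big\{\varphi_x=\max_{|y-x|_1\le r_N}\varphi_y\Big\}\,\delta_{(x/N,\ \varphi_x-b_N)}.$$
Put $m_N=2\log N-\frac34\log\log N$.

### Previous results

For $p=1$ and $b_N=m_N$, Biskup and Louidor [BL1, Theorem 1.1] proved that $\eta_N\Rightarrow\mathrm{PPP}(Z_2(dx)\otimes e^{-2h}dh)$ whenever $r_N\to\infty$ and $r_N/N\to0$. The random measure $Z_2$ on $(0,1)^2$ is finite, non-atomic and charges every open set. Later work treated general domains and identified $Z_2$ as a multiple of critical Gaussian multiplicative chaos [BL2], added the local shapes of the peaks [BL3], and proved joint convergence with the field [BGL]. All of this concerns $p=1$.

For $p<1$, the best result I know of concerns the maximum alone. Building on [DRZ], Schweiger and Zeitouni [SZ, Theorem 1.2] found $p_*<1$ such that $\max\varphi-m_N$ converges in law for $p>p_*$ and almost every $\omega$. They also treat i.i.d. uniformly elliptic conductances. They leave open the random measure describing the near-maximizers, and they ask whether one can take $p_*=1/2$.

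### New results

For $x\in\mathcal C$ define the excess resistance
$$T_x=\sup_{r\ge1}\big(G_{\Lambda(x,r)}(x,x)-\log r\big),$$
and put $T_x=0$ for $x\notin\mathcal C$.

**Theorem 1.** The limit
$$\kappa(p)=\lim_{t\to\infty}-t^{-1}\log\mathbf P(T_0\ge t)$$
exists. It lies in $(0,\infty)$ for $p<1$, and $\kappa(1)=\infty$. Moreover $\kappa(p)>2$ for $p$ sufficiently close to $1$, while $\kappa(p)<2$ for $0.9\le p\le0.99999$.

Write the continuum Green function of a rectangle $U$ as $-\log|x-y|+H_U(x,y)$, and let $H=H_{(0,1)^2}$. Let $\Phi$ be the continuum free field on $(0,1)^2$ with this covariance. For $\gamma<2$ let
$$Z_\gamma(dx)=e^{\gamma^2H(x,x)/2}:\!e^{\gamma\Phi(x)}\!:dx$$
be its subcritical multiplicative chaos. This measure is non-atomic and has integrable total mass.

**Theorem 2.** Let $p\in(1/2,1]$ satisfy $\kappa(p)\neq2$, and put $\gamma=\min\{2,\sqrt{2\kappa(p)}\}$. There is a deterministic sequence $b_N$ such that, for almost every $\omega$,
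$$\eta_N\Rightarrow\mathrm{PPP}\big(Z_\gamma(dx)\otimes e^{-\gamma h}dh\big)$$
in the vague topology on $[0,1]^2\times\mathbb R$. More precisely:

- **(a)** If $\kappa>2$, then $b_N=m_N+c(p)$, and any $r_N\to\infty$ with $r_N/N\to0$ is allowed.
- **(b)** If $\kappa<2$, then $b_N/\log N\to\frac2\gamma+\frac\gamma2>2$, and any $r_N\ge(\log N)^{C(p)}$ with $r_N/N\to0$ is allowed.

In both cases $\max\varphi-b_N$ converges in law. The conclusion of (a) also holds for i.i.d. conductances bounded away from $0$ and $\infty$.

The theorem of [BL1] is the case $p=1$, which we use as an input. It extends, with the same limit, to all $p$ with $\kappa(p)>2$. When $\kappa(p)<2$, rare traps of resistance of order $\log N$ carry the extremes, and the chaos becomes subcritical. In particular, the answer to the question of [SZ] is negative: necessarily $p_*\ge0.99999$. We do not treat $\kappa=2$, and we do not claim that $\kappa$ is monotone in $p$.

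Sections 2–4 deduce Theorem 2 from Theorem 1, which is proved in Section 5.

## 2. Preliminaries

We use the Markov property of the free field and the comparison inequalities of Slepian and Kahane. If $X'$ is centred Gaussian and independent of $X$, then evaluating it at the maximizer of $X$ gives
$$P(\max X\ge t)\le2P(\max(X+X')\ge t).\tag{2.1}$$

### Green functions

We use the following result of Dario and Gu [DG, Theorem 2], valid for supercritical i.i.d. conductances in $\{0\}\cup[\lambda,1]$. For $y\in\mathcal C$ there is a function $\Gamma(\cdot,y)$ on $\mathcal C$ with $-\Delta\Gamma(\cdot,y)=2\pi a\,\delta_y$ and
$$\big|\Gamma(x,y)+\log|x-y|\big|\le C|x-y|^{-1/2}\quad\text{for }|x-y|\ge M_y,\qquad\mathbf P(M_y>r)\le Ce^{-cr^c}.$$
Take $M_y\ge1$ to be the least admissible integer. For $y\notin\mathcal C$, let $M_y$ be the least integer exceeding the diameter of the cluster of $y$. Then $(M_y)$ is stationary and satisfies the same tail bound.

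Let $X_U$ be the exit point from $U$ of the random walk on $\mathcal C$. For $x,y\in\mathcal C\cap U$ with $d=\operatorname{dist}(y,U^c)\ge M_y$,
$$G_U(x,y)=\Gamma(x,y)-E_x\Gamma(X_U,y)=\Gamma(x,y)+E_x\log|X_U-y|+O(d^{-1/2}).\tag{2.2}$$
Together with the maximum principle, this gives
$$-\log(|x-y|\vee M_y)-C\le\Gamma(x,y)\le\Gamma(y,y)\le T_y,\tag{2.3}$$
$$T_y-C\le G_{\Lambda(y,r)}(y,y)\le T_y+\log r\qquad(r\ge M_y).\tag{2.4}$$

Almost surely, whenever $U_N$ are lattice rectangles with $U_N/N\to U$,
$$G_{U_N}(x,y)=\Gamma(x,y)+\log N+H_U(x/N,y/N)+o(1),\tag{2.5}$$
uniformly for $x/N,y/N$ in compact subsets of $U$.

To prove this, note that $\max_{|y|\le N^2}M_y$ is eventually at most polylogarithmic in $N$. Suppose $x_N/N\to x$, and let $\mu$ be a limit point of the rescaled exit laws from $x_N$. For $z\notin\overline U$ choose $z_N\in\mathcal C$ with $z_N/N\to z$. Since $\Gamma(\cdot,z_N)$ is harmonic in $U_N$, we get $\int\log|w-z|\,\mu(dw)=\log|x-z|$. Expanding at $z=\infty$ shows that $\mu$ integrates each harmonic polynomial to its value at $x$. These polynomials are dense in $C(\partial U)$ by Walsh's theorem. Hence $\mu$ is harmonic measure, and (2.2) gives (2.5).

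### A convergence criterion

**Lemma 3.** Let $Z$ be a finite non-atomic random measure and $r_N/N\to0$. Suppose that for all $f\in C([0,1]^2)$ and $\lambda>0$,
$$P\Big(\max_x\big(\varphi_x+f(x/N)\big)\le b_N\Big)\to E\exp\Big(-\int e^{\gamma f}dZ\Big),\tag{2.6}$$
$$\lim_{\varepsilon\downarrow0}\limsup_NP\big(\exists x,y:\ \varphi_x,\varphi_y\ge b_N-\lambda,\ r_N/2<|x-y|\le\varepsilon N\big)=0.\tag{2.7}$$
Then $\eta_N\Rightarrow\mathrm{PPP}(Z\otimes\gamma e^{-\gamma h}dh)$.

*Proof.* By (2.7), $(\eta_N)$ is tight, and no two atoms of a limit point $\eta$ share a spatial coordinate. Off the event in (2.7), each $x$ with $\varphi_x\ge b_N-\lambda$ is within $r_N/2$ of a local maximum that is at least as high, namely the maximizer over $\Lambda(x,\varepsilon N/2)$.

Thus (2.6) gives the probability that $h+f(x)\le0$ at every atom of $\eta$, and it agrees with the probability for the stated Poisson process. Monotone approximation extends this to upper semicontinuous $f$. By Choquet's theorem, these probabilities determine the law of the closed set $\bigcup_{(x,h)\in\eta}\{x\}\times(-\infty,h]$. This set determines $\eta$, because the spatial coordinates are distinct. ∎

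A deterministic factor in the intensity can be absorbed by adding a constant to $b_N$.

## 3. The case $\kappa>2$

Following an idea of [DRZ], we compare $\varphi$ with a field that matches its covariance at microscopic and macroscopic distances.

Let $h^N$ be the field for $p=1$. We use three published facts.

- **(H1)** [BL3, Theorem 2.1]. The extreme local maxima of $h^N$, marked by their shapes $(h^N_x-h^N_{x+z})_z$, converge to $\mathrm{PPP}(Z_2\otimes e^{-2h}dh\otimes\nu)$. Here $\nu$ is a probability law on shapes $\phi\ge0$ with $\phi_0=0$. Also $\max h^N-m_N$ is tight [BDZ].
- **(H2)** [DZ, Theorem 1.1]. For fixed $\lambda$, the probability that $h^N$ exceeds $m_N-\lambda$ at two points whose distance lies in $[r,N/r]$ tends to zero as $N\to\infty$ and then $r\to\infty$.
- **(H3)** [M]. Let $\mathcal R$ be the branching random walk on the dyadic squares of $[0,2^k)^2$, with $\mathcal N(0,\log2)$ increments. For $\beta>2$, the sums $\sum_xe^{\beta(\mathcal R_x-m_{2^k})}$ are tight.

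Write $\mathfrak l(x,y)=\log\big(N/(|x-y|\vee1)\big)$. Below, $\xi$ is an independent standard Gaussian.

**Lemma 4.** For $\beta>2$ there is a nondecreasing function $\psi_\beta$ with $\psi_\beta(0+)=0$ and the following property. Let $X,X'$ be independent centred Gaussian fields on a subset of $V_N$. Suppose $Y=X+X'$ has covariance at least $\mathfrak l+2$. Then for all $u_x\ge0$,
$$E\Big[1\wedge\sum_xu_xe^{\beta(X_x-m_N)}\Big]\le\psi_\beta\Big(N^{-2}\sum_xu_xe^{\beta^2(\operatorname{Var}Y_x-\log N)/2}\Big).$$

*Proof.* Given $X$, Jensen's inequality shows that adding $X'$ does not decrease the sum, with probability at least $1/2$. So we may replace $X$ by $Y$ at the cost of a factor $2$.

Take $N\le2^k<2N$. Then $\mathcal R$ has covariance at most $\mathfrak l+2$ and variance at least $\log N$. Kahane's inequality for the concave function $1\wedge\cdot$ lets us replace $Y$ by $\mathcal R$, with weights $u_xe^{\beta^2(\operatorname{Var}Y_x-\log N)/2}$. The resulting expectation is concave in the weights and invariant under automorphisms of the tree. It can therefore only increase when all weights are replaced by their average. Now apply (H3). ∎

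Fix $\beta_0\in(2,3)$ with $\beta_0^2/2<\kappa$. Put $a_x=C+\log M_x$ with $C$ large. By (2.2) and (2.3), Lemma 4 applies for large $N$ with $X=\varphi$ and $Y_x=\varphi^{\Lambda(0,4N)}_x+a_x\xi$. It gives
$$E\Big[1\wedge\sum_xu_xe^{\beta_0(\varphi_x-m_N)}\Big]\le\psi_{\beta_0}\Big(CN^{-2}\sum_xu_xv_x\Big),\qquad v_x=e^{\beta_0^2(T_x+a_x^2)/2}.\tag{3.1}$$
Hölder's inequality gives $\mathbf Ev_0<\infty$, so the ergodic theorem controls the right side. In particular $\sum_xe^{\beta_0(\varphi_x-m_N)}$ is tight. Sums with exponent $\beta>\beta_0$ are controlled by $\sum t_x^\beta\le(\sum t_x^{\beta_0})^{\beta/\beta_0}$. For $h^N$, (3.1) holds with any exponent above $2$ and with bounded $v_x$.

Let $\mathcal G(K)$ be the class of centred Gaussian fields on subsets of $V_N$ whose covariance is within $K$ of $\mathfrak l$.

**Lemma 5.** Let $\mathcal P_r$ be the set of pairs $\{x,y\}$ with $r\le|x-y|\le N/r$. As $N\to\infty$ and then $r\to\infty$, uniformly over $X\in\mathcal G(K)$,
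$$\max_{\mathcal P_r}(X_x+X_y)-2m_N\to-\infty,\qquad\sum_{\mathcal P_r}e^{\beta(X_x+X_y-2m_N)}\to0\quad(\beta>\beta_0),$$
in probability.

*Proof.* For a large integer $A$, let $\tilde h_x=h^{3AN}_{A(x+(N,N))}$. Its covariance is $\mathfrak l(x,y)+1_{\{x=y\}}\log A+O(1)$. For $e=\{x,y\}$ write $X_e=X_x+X_y$, and similarly $\tilde h_e$. Then
$$s_e^2:=\operatorname{Var}\tilde h_e-\operatorname{Var}X_e=2\log A+O_K(1).$$
Distinct pairs share at most one point. So for large $A$ and $e\neq e'$,
$$\operatorname{Cov}(\tilde h_e,\tilde h_{e'})\le\operatorname{Cov}(X_e,X_{e'})+\log A+O_K(1)\le\operatorname{Cov}(X_e+s_e\xi,\,X_{e'}+s_{e'}\xi).$$
Slepian's inequality and (2.1) give $P(\max X_e\ge t)\le2P(\max\tilde h_e\ge t)$. The first claim follows from (H2) and tightness of the maximum.

The sum in the second claim is at most
$$e^{(\beta-\beta_0)(\max X_e-2m_N)}\Big(\sum_xe^{\beta_0(X_x-m_N)}\Big)^2,$$
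and the last factor is tight by Lemma 4. ∎

For $g\ge0$ put $\mathcal L_\beta(c,g)=E\exp(-c\int g^{2/\beta}dZ_2)$.

**Lemma 6.** Let $W_z=W(\tau_{kz}\omega,\xi_z)\ge0$, where $k$ is a fixed positive integer and the $\xi_z$ are i.i.d. and independent of $(\omega,h^N)$. Assume that $EW_z\le C$ for all $\omega$ and that $W$ is not almost surely zero. For $\beta>2$ there is a deterministic $c\in(0,\infty)$ such that, almost surely, for all continuous $g\ge0$,
$$E\exp\Big(-\sum_zg(z/N)W_ze^{\beta(h^N_z-m_N)}\Big)\to\mathcal L_\beta(c,g).$$

*Proof.* First suppose $W$ depends on finitely many edges, and average over $\omega$ as well. By concavity, (3.1) for $h^N$ also applies to independent random weights, with their means on the right. Using it with an exponent in $(2,\beta)$ shows that the sum is tight, and that points below $m_N-\lambda$ contribute negligibly as $\lambda\to\infty$.

By (H2), with high probability the remaining points lie within a bounded distance of local maxima, and these are far apart. So by (H1) the sum converges in law to $\sum_ig(x_i)e^{\beta h_i}S_i$, where the $S_i$ are independent copies of $S=\sum_zW_ze^{-\beta\phi_z}$. The Laplace transform of this limit is $\mathcal L_\beta(c,g)$, with
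$$c=C_\beta\,\mathbf EE\,S^{2/\beta}\ge C_\beta\,\mathbf EE\,W_0^{2/\beta}.\tag{3.2}$$
Tightness gives $c<\infty$.

Changing one edge affects boundedly many $W_z$. Since $1\wedge t\le t^{2/\beta}$, it changes the expectation given $\omega$ by at most $C\max_zEe^{2(h^N_z-m_N)}\le N^{-2+o(1)}$. There are $O(N^2)$ relevant edges, so McDiarmid's inequality and Borel–Cantelli give almost sure convergence.

For general $W$, approximate it in $L^1$ by its conditional expectations given $\xi_0$ and finitely many edges. The error is controlled by (3.1) and the ergodic theorem. The constants stay away from $0$ by (3.2), and away from $\infty$ by tightness. It suffices throughout to treat a countable dense set of $g$. ∎

### Proof of Theorem 2(a)

Fix an integer $\beta\ge3$. For a field $X$ write $\mathcal W_g(X)=\sum_xg(x/N)e^{\beta(X_x-m_N)}$. At first let $g\ge0$ be continuous with compact support in $(0,1)^2$.

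*The comparison field.* Take large integers $J\le\ell$. Tile $\mathbb Z^2$ by blocks of side $\ell$. Retain $x\in\mathcal C$ if $M_x,T_x\le J$ and $x$ is at distance at least $\ell/J$ from the complement of its block. Let $S_N$ be the set of retained points with $x/N\in\operatorname{supp}g$. By (3.1) and the ergodic theorem, the discarded points contribute negligibly as $N\to\infty$ and then $J\to\infty$, uniformly in $\ell$.

Let $c_0$ be the value of $\Gamma(0,0)$ for $p=1$. On each block, with corner $o$, let $X$ be an independent copy of $\varphi^{\Lambda(o,\,e^{-c_0}J\ell)}$. With $h$ independent of these copies, put
$$Y_x=h^{\lfloor N/(J\ell)\rfloor}_{\lfloor x/(J\ell)\rfloor}+X_x,\qquad x\in S_N.$$
By Lemma 6, $Ee^{-\mathcal W_g(Y)}\to\mathcal L_\beta(c_{J,\ell},g)$ for a deterministic $c_{J,\ell}\in(0,\infty)$ that does not depend on $g$.

By (2.2), within a block $X$ has covariance $\Gamma(x,y)+\log(J\ell)-c_0+O(1/J)$. With (2.3) and (2.5), this shows for large $N$ that:

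- both $Y$ and $\varphi|_{S_N}$ lie in $\mathcal G(K)$, where $K=K(J,g)$ does not depend on $\ell$;
- their covariances differ by $O(1/J)+o(1)$, except on $\mathcal P_{\ell/J}$.

*Interpolation.* Let $e_x$ be the summands of $\mathcal W=\mathcal W_g$. Then
$$\partial_x\partial_ye^{-\mathcal W}=\beta^2(e_xe_y-1_{\{x=y\}}e_x)e^{-\mathcal W}.$$
Gaussian integration by parts along $\sqrt t\,\varphi+\sqrt{1-t}\,Y$, with $\varphi$ and $Y$ independent, gives
$$\big|Ee^{-\mathcal W(\varphi|_{S_N})}-Ee^{-\mathcal W(Y)}\big|\le\frac{C_\beta}J+o(1)+C_\beta K\sup_{t\in[0,1]}E\Big[e^{-\mathcal W}\sum_{\mathcal P_{\ell/J}}e_xe_y\Big].$$
The last integrand is at most $\mathcal W^2e^{-\mathcal W}\le1$. So Lemma 5 makes that term vanish as $N\to\infty$ and then $\ell\to\infty$.

Let $c_\beta\in[0,\infty]$ be a limit point of $c_{J,\ell}$ as $\ell\to\infty$ and then $J\to\infty$. We obtain
$$Ee^{-\mathcal W_g(\varphi)}\to\mathcal L_\beta(c_\beta,g).\tag{3.3}$$
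Tightness gives $c_\beta<\infty$. For fixed $J,\ell$, Kahane's inequality gives
$$E[1\wedge\mathcal W(\varphi)]\ge E\big[1\wedge ce^{\beta\sqrt{2K}\xi}\,\mathcal W(Y)\big],$$
so $c_\beta>0$. By (3.1), the limit (3.3) extends to all continuous $g\ge0$ on $[0,1]^2$.

*Zero temperature.* Let $M=\max_x(\varphi_x+f(x/N))-m_N$ and $g=e^{\beta f}$. Then
$$e^{\beta M}\le\mathcal W_g(\varphi)\le e^{(\beta-\beta_0)M}\sum_xe^{\beta_0(\varphi_x+f(x/N)-m_N)},$$
and the last sum is tight. Let $\beta\to\infty$ along a sequence with $c_\beta\to c\in[0,\infty]$. For every $\varepsilon>0$,
$$\limsup_NP(M\le-\varepsilon)\le E\exp\Big(-c\int e^{2f}dZ_2\Big)\le\liminf_NP(M\le\varepsilon).$$
Since $M$ is tight from above, $c<\infty$. If $c=0$, shifting $f$ by constants would give $M\to-\infty$ and $\mathcal W_g(\varphi)\to0$, contradicting $c_\beta>0$. Replacing $f$ by $f\pm\varepsilon$ now gives (2.6) with $b_N=m_N$ and $Z=cZ_2$.

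Finally, (3.1) shows that discarded points, and points near the boundary, are unlikely to exceed $m_N-\lambda$. Lemma 5 applies to the other points and gives (2.7). Lemma 3 completes the proof.

We used only independence of the edges, the estimate of [DG], and $\mathbf Ev_0<\infty$. For uniformly elliptic conductances, (2.4) and Rayleigh monotonicity give $T_0\le C+C\log M_0$. So the proof covers that case too. ∎

## 4. The case $\kappa<2$

Put
$$n=\log N,\qquad\gamma=\sqrt{2\kappa},\qquad Q=\frac2\gamma+\frac\gamma2,\qquad s=\frac Q\gamma-1>0.$$
The strictly convex function
$$F(\sigma)=\kappa\sigma+\frac{Q^2}{2(1+\sigma)}$$
has its minimum $F(s)=2$ at $s$. Also $Q^2/(2(1+s))=1+\kappa/2>\kappa$. So we can fix $s'>s$ and $\chi<2$ with
$$\kappa<\chi<\frac{Q^2}{2(1+s')}.\tag{4.1}$$

Let $\ell=n^{C_0}$, with $C_0\ge2$ so large that $\mathbf P(M_0>\ell)\le e^{-n^2}$. Put $R=\ell^4$, $n'=\log(N/R)$ and $t_x=G_{\Lambda(x,\ell)}(x,x)$. The events $\{M_x>\ell\}$ are negligible in every estimate below. Off them, $|t_x-T_x|=O(\log n)$ by (2.4). Theorem 1 therefore gives
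$$\mathbf P(t_0\ge\sigma n)=N^{-\kappa\sigma+o(1)}.\tag{4.2}$$
The variables $t_x$ and $t_y$ are independent when $|x-y|>3\ell$.

### Traps and the centring

Call $x$ *deep* if $t_x\ge sn/2$. A deep point $x$ is a *root* if:

- all deep points of $\Lambda(x,4R)$ lie in $\Lambda(x,6\ell)$, and $x$ is the lexicographically first of them;
- $G_{\Lambda(x,R)}(y,y)\le s'n$ for all $y\in\Lambda(x,6\ell)$.

These deep points form the *trap* of $x$. Distinct roots are more than $4R$ apart.

Call a deep point $y$ *crowded* if another deep point lies at a distance in $(3\ell,5R]$. Considering the first deep point of $\Lambda(y,3\ell)$ shows the following.

(∗) A deep point $y$ lies in a trap unless it is crowded or some $y'\in\Lambda(y,9\ell)$ has $t_{y'}\ge s'n-O(\log n)$.

For a root $x$, let $L_x$ be the maximum of $\varphi^{\Lambda(x,R)}$ over its trap. Let $\zeta_{v,\rho}$ be an independent $\mathcal N(v,n'+\rho)$ variable. Define $w_x$ and the deterministic number $b_N$ by
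$$w_x=1_{\{x\text{ root}\}}P(L_x+\zeta_{0,0}\ge b_N),\qquad\mathbf Ew_0=N^{-2}.$$
The expectation is continuous and decreasing in $b_N$. The next two bounds show that $b_N$ exists and that $b_N/n\to Q$.

By (4.2) and (∗), with probability $N^{-\kappa s+o(1)}$ the origin lies in a trap and has $t_0\ge sn$. So at level $\beta n$ the expectation is at least $N^{-\kappa s-\beta^2/(2(1+s))+o(1)}$. This exceeds $N^{-2}$ when $0<\beta<Q$.

For $0<\theta<\gamma$ we have $\mathbf Ee^{\theta^2T_0/2}<\infty$, and hence $\mathbf E[1_{\{0\text{ root}\}}Ee^{\theta L_0}]\le N^{o(1)}$. For any set $I$ and $\zeta=\zeta_{v,\rho}$,
$$P(L_0+\zeta\ge b,\ \zeta\in I)\le Ee^{\theta L_0}\,e^{-\theta b}\,E[e^{\theta\zeta};\zeta\in I].\tag{4.3}$$
Since $\gamma Q-\gamma^2/2=2$, taking $\theta$ near $\gamma$ shows that the expectation is below $N^{-2}$ at level $\beta n$ when $\beta>Q$.

For fixed $\varepsilon,A>0$, put
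$$w'_x=1_{\{x\text{ root}\}}\sup_{|v|,|\rho|\le A}P\big(L_x+\zeta_{v,\rho}\ge b_N,\ |\zeta_{v,\rho}-\gamma n|>\varepsilon n\big).$$
Tilting by $e^{\theta\zeta}$ moves the mean of $\zeta$ to $(\theta+o(1))n$. So (4.3), with $\theta$ near $\gamma$, gives $\mathbf Ew'_0\le N^{-2-c}$. The variance condition on roots and (4.1) give the deterministic bound $w_x,w'_x\le N^{-\chi-c}$.

### Estimates for a fixed environment

Let $(X_x)$ be a stationary field, depending on $N$, with dependence range $O(R)$ and values in $[0,N^{-c}]$. Apply Bernstein's inequality on each of $O(R^2)$ sublattices. For each $\delta>0$, almost surely for large $N$, all rectangles $S\subset[-4N,4N]^2$ satisfy
$$\Big|\sum_{x\in S}X_x-|S|\,\mathbf EX_0\Big|\le\delta|S|\,\mathbf EX_0+N^{-c+\delta}.\tag{4.4}$$
Consequently, almost surely, with sums over roots in $[-4N,4N]^2$,
$$\sum_xw_x\delta_{x/N}\to\mathrm{Leb},\qquad\sum_xw'_x\to0,\qquad\sum_{|y-x|\le Ne^{-k}}w_y\le Ce^{-\chi k}\quad(x\in V_N,\ 0\le k\le n).\tag{4.5}$$
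Within $\varepsilon n$ of $\gamma n$, the ratio of the densities of $\zeta_{v,\rho}$ and $\zeta_{0,0}$ is $\exp(\gamma v+\gamma^2\rho/2+O_A(\varepsilon)+o(1))$. Hence
$$\sum_x\sup_{|v|,|\rho|\le A}\Big|P(L_x+\zeta_{v,\rho}\ge b_N)-w_xe^{\gamma v+\gamma^2\rho/2}\Big|\to0.\tag{4.6}$$

*Points outside traps are negligible.* We have
$$P(\varphi_y\ge b_N-\lambda)\le\exp\Big(-\frac{(b_N-\lambda)^2}{2(n+t_y+C\log n)}\Big).$$
By (4.2) and (∗), the $\mathbf E$-mean of this bound, on the event that $y$ lies in no trap, is at most
$$N^{o(1)}\big(N^{-F(s/2)}+N^{-2-\kappa s/2}+N^{-F(s')}\big)\le N^{-2-c}.$$
The three terms correspond to $y$ not being deep and to the two alternatives in (∗). For the last term, replace $t_y$ by its maximum over $\Lambda(y,9\ell)$. Eventually $\max_{V_N}t_y\le Cn$, so the bound may be truncated at $N^{-c}$. By (4.4), its sum over points outside traps tends to zero almost surely.

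*Heights of traps.* Suppose $x$ is a root and $\Lambda(x,R)\subset V_N$. On this ball write $\varphi=\varphi^{\Lambda(x,R)}+\Psi$, with $\Psi$ harmonic, and put $U_x=\Psi(x)$. By (2.2), for $y,y'$ in the trap,
$$\operatorname{Cov}(\Psi(y),\Psi(y'))=E_y\log|X_{V_N}-y'|-E_y\log|X_{\Lambda(x,R)}-y'|+O(R^{-1/2}).$$
Moving $y'$ within the trap changes this by $O(R^{-1/2})$. So $\operatorname{Var}(\Psi(y)-U_x)=O(n^{-4})$. By a union bound, with probability tending to one, the maximum of $\varphi$ on every such trap is $L_x+U_x+O(1/n)$.

At distance at least $\delta N$ from the boundary, (2.2) and (2.5) give $\operatorname{Var}U_x=n'+H(x/N,x/N)+o(1)$. For traps closer to the boundary, use (2.1) to pass to the field on $(-N,2N)^2$. Then (4.5) and (4.6) bound the probability that one of them exceeds $b_N-\lambda$ by $C_\lambda\delta+o(1)$.

So we fix $\delta$, consider only roots in $N[\delta,1-\delta]^2$, and let $\delta\downarrow0$ at the end.

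### Separation

The next lemma uses a truncation in the spirit of [Be].

**Lemma 7.** Let $\mathcal E_x=\{L_x+U_x\ge b_N-\lambda\}$. Then
$$\lim_{k_0\to\infty}\limsup_N\sum_xP\Big(\mathcal E_x\cap\bigcup_{0<|y-x|\le Ne^{-k_0}}\mathcal E_y\Big)=0.$$

*Proof.* Choose $\varepsilon>0$ with $(\gamma+5\varepsilon)^2/2<\chi$. By (4.5) and (4.6), $\sum_xP(\mathcal E_x)$ is bounded, and we may restrict to $|U_x-\gamma n|\le\varepsilon n$.

Consider integers $k\ge k_0$ with $d_k:=Ne^{-k}>4R$. Let $\Psi_k$ be the harmonic part of $\varphi$ in $\Lambda(x,2d_k)$, and put $A_k=\Psi_k(x)$. By (2.2), $\Psi_k$ has covariance $k+O(1)$ on $\Lambda(x,d_k)$. The variable $U_x-A_k$ is independent of $\Psi_k$ and has variance $v_k=\log(2d_k/R)+o(1)\ge1$.

Condition on $L_x$ and on $U_x$ in the above range. Then $A_k$ has mean in $[0,(\gamma+2\varepsilon)k]$, and $U_x-A_k$ has mean in $[0,3v_k]$. So the event
$$\mathcal A_k=\big\{|A_k|\le(\gamma+3\varepsilon)k,\ \ |U_x-A_k|\le\sqrt k\,v_k\big\}$$
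fails with conditional probability at most $Ce^{-ck}$.

Let $y$ be a root with $d_{k+1}<|y-x|\le d_k$. The variable $U_y-\Psi_k(y)$ is independent of $\Psi_k$ and has variance $n'-k+O(1)$. Its covariance with $U_x-A_k$ is $G_{\Lambda(x,2d_k)}(x,y)=O(1)$.

Therefore, given $(A_k,U_x,L_x)$ and on $\mathcal A_k$, the variable $U_y$ is Gaussian with mean at most $(\gamma+4\varepsilon)k$ and variance $n'-k+O(1)$. It is independent of $L_y$. Centring it and adding an independent Gaussian $\zeta'$ of variance $k+O(1)$ produces a copy of $\zeta_{0,0}$. Hence, on $\mathcal A_k$ and for large $k_0$,
$$P(\mathcal E_y\mid A_k,U_x,L_x)\le\frac{w_y}{P(\zeta'\ge(\gamma+4\varepsilon)k+\lambda)}\le w_ye^{(\gamma+5\varepsilon)^2k/2}.$$
By (4.5), the sum over these $y$ is at most $Ce^{-ck}$. Now sum over $k\ge k_0$ and over $x$. ∎

When $r_N\ge24\ell$, points more than $r_N/2$ apart cannot lie in the same trap. So Lemma 7 gives (2.7).

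### Proof of Theorem 2(b)

It remains to prove (2.6). As in [BDZ], divide $V_N$ by lattice lines into $K^2$ nearly equal squares, with $K$ a power of two. Let $\Phi^N$ be the conditional expectation of $\varphi$ given its values on these lines. Discard the roots within $\delta'N$ of the lines. By (4.5) and (4.6), the resulting error vanishes as $\delta'\downarrow0$.

Let $\mathcal N_i$ count the remaining roots in square $i$ with $L_x+U_x+f(x/N)\ge b_N$. Put
$$\mu_i=E(\mathcal N_i\mid\Phi^N),\qquad\pi_i=P(\mathcal N_i\ge1\mid\Phi^N).$$
Given $\Phi^N$, the counts are independent. So they all vanish with conditional probability $\prod_i(1-\pi_i)$, and
$$\Big|\prod_i(1-\pi_i)-e^{-\sum_i\mu_i}\Big|\le\sum_i(\mu_i-\pi_i)+\max_i\mu_i.\tag{4.7}$$
The mean of the first term on the right is $\sum_iE(\mathcal N_i-1)_+$. By Lemma 7 it vanishes as $N\to\infty$ and then $K\to\infty$.

Let $H_i$ be the function $H_U$ for the $i$th continuum square. The variable $U_x-\Phi^N_x$ is independent of $\Phi^N$ and has variance $n'+H_i(x/N,x/N)+o(1)$. By (4.6),
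$$\mu_i-\sum_{x\text{ in square }i}w_x\exp\Big(\gamma f(x/N)+\gamma\Phi^N_x+\tfrac{\gamma^2}2H_i(x/N,x/N)\Big)\to0\quad\text{in }L^1.$$
Indeed, (4.6) applies directly to the terms with $|\Phi^N_x|\le A$. Applied to $U_x$, it also shows that the full means of the two sides agree asymptotically. Since $\Phi^N_x$ has bounded variance, we can let $A\to\infty$.

By (2.5), the covariance of $\Phi^N$ converges uniformly on the retained region. The limit is the continuous covariance of $\Phi_K=E(\Phi\mid\mathcal F_K)$, where $\mathcal F_K$ is generated by $\Phi$ on the grid. In square $i$ we have $\operatorname{Var}\Phi_K(x)=H(x,x)-H_i(x,x)$. Approximating by finite Riemann sums in $L^2$ and using (4.5), we get
$$(\mu_i)_i\Rightarrow\Big(E\Big[\int_{D_i}e^{\gamma f}dZ_\gamma\Bigm|\mathcal F_K\Big]\Big)_i,$$
where $D_i$ is the retained part of square $i$.

The expected maximum of these limits is at most $C\,E\max_iZ_\gamma(D_i)$. This tends to zero as $K\to\infty$, because $Z_\gamma$ is non-atomic. The $\sigma$-fields $\mathcal F_K$ increase and generate $\Phi$. So the sum of the limits tends to $\int e^{\gamma f}dZ_\gamma$ in $L^1$ as $\delta'\downarrow0$, then $K\to\infty$, then $\delta\downarrow0$.

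With (4.7), this proves (2.6) for $Z=Z_\gamma$. Lemma 3 completes the proof. ∎

## 5. Proof of Theorem 1

Notation introduced in this section is local to it. For $p=1$ the variable $T_0$ is bounded, so assume $p<1$. Put
$$\mathsf p(t)=\mathbf P(T_0\ge2\pi at),\qquad\bar\kappa=\limsup_{t\to\infty}-t^{-1}\log\mathsf p(t).$$

Suppose a connected open graph $A$ with $|A|$ vertices is attached to the rest of $\mathcal C$ by a single edge at $y$. If $R_A$ denotes effective resistance in $A$, then
$$T_x\ge2\pi a\,R_A(x,y)-\log|A|\qquad(x\in A).\tag{5.1}$$
Take for $A$ the serpentine path through a $k\times k$ square, attached at one end to an infinite path in a half-plane. This configuration has probability at least $(pq)^{k^2+O(k)}$. Hence
$$\bar\kappa\le\log\frac1{pq}.\tag{5.2}$$

We show that $\mathsf p$ decays exponentially, and that $\mathsf p(t)\le e^{-\theta t+o(t)}$ for every $\theta\in(0,\bar\kappa)$. This gives $\kappa=\bar\kappa/(2\pi a)\in(0,\infty)$.

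Traps cannot simply be put in series, because their deepest points may be enclosed. We therefore cut a trap into parts, close the parts into loops by reflection, and concatenate the loops.

### Chains and necklaces

For a finite subgraph $A$ of $\mathbb Z^2$, let $\mathrm{wt}(A)$ be the probability that its edges are open and all other edges touching it are closed.

A *$B$-chain* is a sequence of vertex-disjoint connected subgraphs, called *beads*, each with at most $B$ vertices. Consecutive beads are joined by one edge, called a *link*. The first and last beads each carry a terminal. A *$B$-necklace* is the cyclic version, with at least two beads.

The resistance of a chain or necklace is the number of links plus the resistances across the beads. It is at most the number of vertices. Sums below run over graphs, and $R(A)$ is the largest total resistance over admissible decompositions of $A$.

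To *thin* a bead is to replace it by a simple path across it, regarded as a sequence of one-vertex beads. Thinning does not decrease resistance.

Throughout, $B$ is large, $\mu=B^{-3/2}$ and $L=B^6$. Constants may depend on $p$ and $\theta$, but not on $B$.

**Lemma 8.** Summing over $B$-necklaces that contain the origin,
$$\sum_A\mathrm{wt}(A)e^{\theta R(A)-\mu|A|/2}\le e^{CB^2}.$$

*Proof.* We adapt Hammersley's concatenation of polygons. In each necklace choose a simple cycle through all the links. Choose vertical edges $e_-$ and $e_+$ in the leftmost and rightmost columns of this cycle, and translate $e_-$ to a fixed position. Fix $e_+$, $v=|A|$ and $\rho=\lfloor R(A)\rfloor$, and let $\sigma$ be the total weight of this class.

Thin, along the cycle, all beads within distance $2B$ of $e_\pm$. Delete $e_\pm$, and attach outward horizontal paths of length $B$ to their four endpoints. These paths meet nothing else, and they end beyond all the beads. We have changed $O(B^2)$ edges, all near $e_\pm$.

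Join $j$ such graphs from left to right, and connect the two rightmost ends. The result is a chain of resistance at least $j\rho$, with $O(j)$ vertices and both terminals on the far left. Attach one terminal to infinity in the left half-plane.

The construction is at most $e^{CB^2j}$-to-one, and different outcomes give disjoint events. So its total probability is at least $c(\sigma e^{-CB^2})^j$. Letting $j\to\infty$ and using (5.1) gives $\sigma\le e^{CB^2-\bar\kappa\rho}$.

For given $v$ there are $O(v^4)$ choices of translation, $e_+$ and $\rho$. Summing against $e^{-\mu v/2}$ proves the lemma. ∎

The *rim* of an $L\times L$ square of vertices is the set of its vertices with a neighbour outside. A *pattern of type* $(\tau,m)$ is a disjoint union of $B$-chains in the square with $m\ge1$ vertices on the rim. Here $\tau$ is a set of edges leaving the square, attached bijectively to the chain terminals. Define $\mathrm{wt}_\square$ like $\mathrm{wt}$, using only edges inside the square.

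**Lemma 9.** Summing over patterns of type $(\tau,m)$,
$$\Theta(\tau,m):=\sum_A\mathrm{wt}_\square(A)e^{\theta R(A)-\mu|A|}\le e^{CmB^4}.$$

*Proof.* *Reflection.* Place any $k^2$ patterns of this type in a $k\times k$ array, reflecting alternate rows and columns so that the marked edges match. Add the marked edges. An even number of them leave the array; join these in consecutive pairs along the surrounding lattice circuit.

The result is a disjoint union $A$ of at most $\nu:=mk^2$ necklaces. The construction is injective. Also, $\mathrm{wt}(A)e^{\theta R(A)-\mu|A|}$ is at least $e^{-C\nu-CkL}$ times the product of the $k^2$ summands.

*Merging.* Split each necklace into as few segments as possible, each having at most $B^3$ consecutive beads. Suppose two segments from different necklaces are joined by two lattice edges whose endpoints lie in four distinct beads. Add these two edges. In each segment, delete the beads and links strictly between its two chosen beads. This merges the two necklaces into one.

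Split again and repeat until no merge is possible, and call the result $A^*$. There are at most $\nu$ merges. Each acts within a connected set of $O(B^4)$ vertices and lowers $\mathrm{wt}\cdot e^{\theta R-\mu|\cdot|}$ by a factor of at most $e^{CB^4}$.

There are at most $k^2L^2e^{CB^4}$ such connected sets. Using $\sum_{i\le\nu}x^i/i!\le(e+ex/\nu)^\nu$, we see that each $A^*$ has at most $e^{C\nu B^4}$ preimages.

*Contacts.* If two segments from different necklaces of $A^*$ are adjacent, the bipartite adjacency graph of their beads has no matching of size two. So all edges between them touch one bead, and there are at most $4B$ such edges.

The adjacency graph of the segments is planar and has at most $|A^*|/B^3+\nu$ vertices. Hence at most $12|A^*|/B^2+12B\nu$ lattice edges join distinct necklaces. If $A_i$ are the necklaces of $A^*$, then for large $B$,
$$\mathrm{wt}(A^*)\le e^{\mu|A^*|/2+CB\nu}\prod_i\mathrm{wt}(A_i).$$
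Lemma 8 now gives
$$\Theta(\tau,m)^{k^2}\le e^{CkL+C\nu B^4}\sum_{i\le\nu}\frac{\big((kL+2)^2e^{CB^2}\big)^i}{i!}\le e^{CkL+C'mk^2B^4}.$$
Let $k\to\infty$. ∎

### Cutting a trap into chains

*Step 1: small cuts.* Let $r=t^{C}$, with $C$ so large that $\mathbf P(M_0>r)\le e^{-t^2}$. Work on the event $\{T_0\ge2\pi at,\ M_0\le r\}$. Let $u=G_{\Lambda(0,r)}(\cdot,0)/(2\pi a)$, the potential of a unit current from $0$.

By (2.4), $u(0)\ge t-C$. We have $|\nabla u|\le1$ on open edges, and the Dirichlet energy of $u$ is $u(0)$. The truncation of $u$ to an interval $I$ has energy at most $|I|$.

The duals of closed edges form a subcritical percolation, whose cluster sizes have exponential tails [G]. Let $\Xi$ be the total number of edges in dual clusters that come within distance $2r$ of the origin and have more than $\log^2t$ edges. The BK inequality gives, for small $c$ and large $t$,
$$\mathbf Ee^{c\Xi}\le\Big(1+\sum_{j>\log^2t}e^{-cj}\Big)^{Cr^2}\le2.\tag{5.3}$$

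Put $w=\lceil\log^6t\rceil$. For $i\ge0$, let $v_i$ be the number of vertices with $u\in(iw,(i+1)w]$. Integrate the number of open edges crossing a level over the middle third of this interval. By Cauchy–Schwarz and the energy bound, the integral is at most $C\sqrt{v_iw}$. So some level $\lambda_i$ in the middle third is crossed by $c_i\le C\sqrt{v_i/w}$ open edges.

Given $k$, call the edges crossing the levels $\lambda_i$, $i\ge k$, *cut edges*. Call the open components of the sets $\{\lambda_i<u\le\lambda_{i+1}\}$, $i\ge k$, *pieces*.

The outer boundary of a piece $P$ is a dual circuit of length at least $\sqrt{|P|}$. It consists of duals of closed edges and cut edges. It contains at least one cut edge, since $P\subset\mathcal C$. So each of its closed edges belongs to a dual cluster that touches the dual of a cut edge. Each edge borders at most two pieces, and hence
$$\sum_P\sqrt{|P|}\le2\Xi+C\log^2t\sum_{i\ge k}c_i.\tag{5.4}$$

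Put $S_k=\sum_{i\ge k}\sqrt{v_i}$. Each piece meets at most two of the intervals, so (5.4) gives
$$S_{k+1}\le4\Xi+CS_k/\log t\le4\Xi+S_k/2.$$
Since $S_0\le Cr^2$, the choice $k=\lceil\log^2t\rceil$ gives $S_k\le8\Xi+1$. Fix this $k$; then $\lambda_k=o(t)$. The same circuit argument shows that the component of $0$ in $\{u>\lambda_k\}$ has diameter at most $2\Xi+1$.

Antal and Pisztora [AP, Theorem 1.1] show that the probability that $0$ is connected to $y$, but only by paths longer than $C|y|$, decays exponentially in $|y|$. Combine this with (5.3). Outside an event of probability $Ce^{-cs}$, we have $\Xi\le s$, and there is a simple open path $\pi$ of length at most $Cs$ from $0$ to $\{u\le\lambda_k\}$. Stop $\pi$ when it first enters this set.

The existence of $\pi$ forces $u(0)\le\lambda_k+Cs$, which is impossible if $s$ is a small multiple of $t$. Thus $\mathsf p$ decays exponentially.

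Now take $s$ to be a large multiple of $t$, so that the exceptional probability is at most $e^{-\theta t}$. Off the exceptional event,
$$|\pi|\le Ct,\qquad\#\{\text{cut edges}\}\le Ct/\log^3t,\qquad\sum_P\sqrt{|P|}\le Ct.$$

*Step 2: chains.* Fix a large integer $J$; the constants $C$ will not depend on it. Call a piece *small*, *medium* or *large* according as its size is at most $B$, in $(B,B^{30}]$, or larger. By pigeonhole, for some $B\in\{w^{30^j}:0\le j<J\}$, at most $Ct/J$ vertices of $\pi$ lie in medium pieces. Call these the *medium vertices*. There are at most $Ct/B^{15}$ large pieces.

Regard the small pieces, the large pieces and the individual medium vertices as nodes. The path $\pi$, without its last vertex, induces a walk on the nodes. Erase its loops, keep the edge of $\pi$ used for each remaining step, and delete the large pieces. This leaves at most $Ct/B^{15}$ disjoint open $B$-chains, with at most $CtB$ vertices in total.

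Let $d_i$, $E_i$ and $R_i$ be the drop of $u$ along chain $i$, the energy of $u$ on it, and its resistance. Each deleted piece accounts for a drop of at most $2w+2$, so $\sum d_i\ge u(0)-o(t)$. Also $d_i^2\le R_iE_i$ and $\sum E_i\le u(0)$. Therefore
$$\sum_iR_i\ge\sum_i(2d_i-E_i)\ge t-o(t).$$

*Step 3: patterns.* Tile $\mathbb Z^2$ by $L\times L$ squares, shifted so that at most $CtB/L$ chain vertices lie on rims. Thin every bead that meets a rim. Each bead now lies in one square.

Cut the chains at the links between squares, and discard the first and last part of each chain. The loss of resistance is at most $CtL^2/B^{15}+CtB/L=o(t)$. What remains in each occupied square is a pattern, and $\sum m\le CtB/L$.

Let $X$ consist of the cut edges and of all edges touching a medium vertex or a thinned bead. An edge inside a square that touches its pattern, but does not belong to it, is closed or lies in $X$. We have $|X|\le Ct/J+o(t)$.

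The data consisting of $B$, the shift, $X$ and all the pattern types take at most $e^{Ct/J+o(t)}$ values. Indeed, the medium vertices form $O(t/\log^3t)$ lattice paths of total length at most $Ct/J$. The endpoints of these paths, and all the other data, are specified by $O(t/\log^3t)$ vertices and edges in a box of polynomial size.

Different squares use disjoint sets of edges. A union bound and Lemma 9 give
$$\begin{aligned}
\mathsf p(t)&\le2e^{-\theta t}+e^{Ct/J+o(t)}\max_{\text{data}}\Big[q^{-|X|}\,e^{-\theta t+o(t)+C\mu tB}\prod_{\text{occupied squares}}\Theta(\tau,m)\Big]\\
&\le\exp\big(-\theta t+Ct/J+o(t)\big).
\end{aligned}$$
Here we used that $\mu B=B^{-1/2}$ and $B^5/L=1/B$ tend to zero. Since $J$ is arbitrary, the limit $\kappa$ exists.

### Both phases occur

Schweiger and Zeitouni verify their conditions (A.1) and (B.1) for $p$ close to $1$ [SZ, §1.3]. These provide numbers $\mathsf T_x$ with two properties. First, $G_U(x,x)\le\log N+\mathsf T_x$ for every box $U\ni x$ of side $N$. Second, the set $\{\mathsf T_x\ge t\}$ has density at most $Ce^{-(2+\varepsilon)t}$. Hence $T_x\le\mathsf T_x+C$, and the ergodic theorem gives $\kappa>2$.

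For the other phase we bound $a$ from below. For a dual vertex $z$, let $\psi(z)$ be the average second coordinate over its dual cluster $C_z$. The field $\chi(z)=\psi(z)-z_2$ is stationary.

The differences of $\psi$ across primal edges define a stationary divergence-free flow. It vanishes on closed edges, has mean $e_1$, and has energy per site at most $1+8\mathbf E\chi^2$. Restricting it to $\mathcal C$ preserves the mean, because a divergence-free flow on a finite cluster has zero total displacement. Pairing this flow with the gradient in (1.1) and using Cauchy–Schwarz gives $1/a\le1+8\mathbf E\chi^2$.

Mass transport, lattice symmetry and path counting give
$$\mathbf E\chi^2=\frac14\mathbf E\Big[\frac1{|C_z|}\sum_{y\in C_z}|y-z|^2\Big]\le\frac14\mathbf E\sum_{y\in C_z}|y-z|\le\sum_{j\ge1}j\,3^{j-1}q^j=\frac q{(1-3q)^2}.$$
Thus $1/a\le1+17q$ for $q\le0.1$. By (5.2),
$$2\pi\kappa\le(1+17q)\log\frac1{pq}.$$
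For $q$ in $[10^{-5},10^{-3}]$, $[10^{-3},10^{-2}]$ and $[10^{-2},10^{-1}]$, the right side is at most $1.017\cdot11.52$, $1.17\cdot6.91$ and $2.7\cdot4.62$ respectively. All three are below $12.5<4\pi$. So $\kappa<2$ for $0.9\le p\le0.99999$. ∎

**Related ideas.** Resistances of logarithmic order in percolation clusters were studied by Abe [A]. A similar change from critical to subcritical intensity occurs for branching random walks with independent perturbations of the last generation [GM].
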